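\documentclass[11pt]{amsart}
\usepackage{times}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cU{\mathcal U}
\newcommand\cX{\mathcal X}

\begin{document}

\title[Mean Field FBSDEs without Monotonicity]{Mean Field Forward-Backward SDEs without Monotonicity: Generic Finiteness, the Master Equation and Exact Nash Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

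\subjclass[2020]{Primary 60H10, 49N80; Secondary 91A16, 47H11}

\begin{abstract}
We describe the set of solutions of a fully coupled, uniformly elliptic forward-backward system of McKean-Vlasov type with smooth bounded coefficients. We assume no monotonicity, potential structure or smallness, and we do not perturb the coefficients. For an open and dense set of initial laws, the solutions are nondegenerate, their number is finite and odd, and each extends to a local classical solution of the master equation. For a mean field game started from such a law, the solutions are precisely the limits of the exact Nash equilibria of $N$-player games in which each player watches the population through an arbitrarily small private noise. If the players observe only their own states, the $N$-player game and the mean field game have the same number of equilibria for all large $N$.
\end{abstract}

\maketitle

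\section{\textbf{Introduction}}

Forward Backward Stochastic Differential Equations (FBSDEs) of McKean-Vlasov type describe the equilibria of the mean field games of Lasry and Lions \cite{LL} and the extremals of McKean-Vlasov control problems. Carmona and Delarue \cite{CD} proved that a uniformly elliptic system of this type has a solution on any time interval, without any convexity assumption. They also gave an example with a continuum of solutions, and explained it by the absence of smoothing in the measure variable.

Most of the later theory works under conditions which force uniqueness. The master equation has been solved in small time \cite{CCD,MZZ} and under monotonicity conditions \cite{CDLL,GMMZ,JM}, and uniqueness has been restored by adding suitable common noises \cite{D19,DO}. Outside these regimes three basic questions remain. Are the solutions at least locally unique and stable? Do they come from solutions of the master equation? Are they limits of Nash equilibria of finite games? On the last question, closed-loop equilibria are known to accumulate at weak, possibly random, solutions, but the general converse results only produce approximate equilibria \cite{Lacker,Djete}. Exact equilibria with perfect observation can miss some solutions \cite{CDFP,DF}.

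In this paper we answer these questions for generic initial laws and arbitrary smooth bounded coefficients. We treat systems of the same form as in \cite{CD}: the backward component is a vector, and the volatility may depend on it and on the joint law of the two components. Theorem \ref{th:main} shows that, for an open and dense set of initial laws, there is a finite, odd number of solutions, all of them nondegenerate. An arbitrarily small random perturbation of any initial law falls in this set almost surely. Theorem \ref{th:master} shows that, above this set, the multivalued decoupling field is a finite union of classical solutions of the master equation. Theorem \ref{th:games} identifies the solutions of a mean field game with the limits of exact Nash equilibria, when the players observe each other with some noise. The main step is Proposition \ref{pr:transversal}: at every solution, however degenerate, variations of the initial law fill the cokernel of the linearized system.

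The closest results concern potential games. Briani and Cardaliaguet \cite{BC} introduced stable solutions, which we call nondegenerate, and proved that a minimizing solution is stable when restarted at a later time. Cardaliaguet and Souganidis \cite{CS} proved that the minimizer is unique and stable for an open and dense set of initial conditions. These arguments use minimality, so they apply neither to the other equilibria nor to games without a potential. Bressan and Nguyen \cite{BN} study deterministic games which are generic with respect to their coefficients. For an optimal stopping game, Nutz, San Martin and Tan \cite{NST} relate a transversality condition to the approximation by exact equilibria. Games in which the players see only their own states go back to \cite{LL}; see \cite{LamM} for recent results in a setting with uniqueness.

Our method borrows from several sources. Generic finiteness and oddness are classical for economies and finite games \cite{Debreu,Harsanyi}. The combination of infinite dimensional transversality \cite{Smale} with unique continuation was used for elliptic problems by Saut and Temam \cite{ST}. The weighted estimate in Lemma \ref{le:uc} is that of Lions and Malgrange \cite{LM}, whose method also appears in \cite{BC,CS}. In Section \ref{se:applications} we use the convex set of densities of Bene\v s \cite{Benes}, the compactness which comes from absolutely continuous information \cite{MW}, and the entropy method of \cite{JW}. The idea that noisy observation makes a single player negligible is in \cite{FLP}.

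Our results have three limitations. We ask for more smoothness than \cite{CD}, there is no common noise, and Theorem \ref{th:games} does not cover perfect observation. Theorems \ref{th:main} and \ref{th:master} are proven in Section \ref{se:fbsde}, and the applications are given in Section \ref{se:applications}.

\section{\textbf{The Set of Solutions of a Forward-Backward System of McKean-Vlasov Type}}
\label{se:fbsde}

\subsection{Notation}

We fix $T>0$ and an $m$-dimensional Wiener process $W$. The space $\cP_2(\RR^d)$ carries the Wasserstein distance $W_2$, whose balls are convex. We write ${}^\dagger$ for transposition and $a:a'$ for the trace of $aa'$. Throughout, $E$ is a real Banach space and $\cC=C([0,T];E)$ has the supremum norm. Constants $C$ and $c>0$ may change from line to line.

For an integer $k\ge0$, let $\cX^k$ be the space of measurable functions $v$ on $[0,T]\times\RR^d$ such that $v_t=v(t,\cdot)$ is bounded in the H\"older space $C_b^{k+1/2}(\RR^d)$, essentially uniformly in $t$. Let $\cU^k$ be the space of $v\in\cX^{k+2}$ which are Lipschitz in time with $\partial_tv\in\cX^k$.

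\subsection{Assumptions and Statement of the Main Results}

Given $s\in[0,T]$ and a random variable $X_s$ with law $\mu\in\cP_2(\RR^d)$, independent of $W$, we look for the adapted square integrable solutions on $[s,T]$ of
\begin{equation}
\label{fo:fbsde}
\begin{split}
&dX_t=B(t,X_t,Y_t,Z_t,\xi_t)\,dt+\Sigma(t,X_t,Y_t,\xi_t)\,dW_t,\\
&dY_t=-F(t,X_t,Y_t,Z_t,\xi_t)\,dt+Z_t\,dW_t,\qquad Y_T=G(X_T,\xi_T),\\
&\xi_t=\EE[\Phi(X_t,Y_t)].
\end{split}
\end{equation}
The processes $X$, $Y$ and $Z$ take values in $\RR^d$, $\RR^p$ and $\RR^{p\times m}$. The law of $(X_t,Y_t)$ enters through the integral of a given function $\Phi:\RR^d\times\RR^p\to E$. We make the following assumptions.

\vskip4pt
(A1) The functions $B$, $F$, $\Sigma$ and $G$ are bounded and of class $C^\infty$. Each of their derivatives is bounded when $\xi$ stays in a bounded subset of $E$.

\vskip4pt
(A2) The function $\Phi$ is of class $C^\infty$ and its derivatives of each order $j\ge1$ are bounded. There is a bounded linear projection $\Pi$ of $E$ such that $\Pi\Phi(x,y)$ does not depend on $y$ and $G(x,\xi)=G(x,\Pi\xi)$.

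\vskip4pt
(A3) There is $c>0$ such that $\Sigma\Sigma^\dagger\ge cI_d$.

\vskip4pt
The second part of (A2) says that, as in \cite{CD}, the terminal condition involves the law of $X_T$ but not that of $Y_T$.

\begin{remark}
\label{re:features}
Since $E$ is arbitrary, the usual smooth interactions have this form. Let $\Psi(q,x,y)$ be bounded with bounded derivatives of all orders, where $q$ is a parameter in a Banach space. Set $M_j=1+\max_{i\le j}\|\partial_q^j\partial_{(x,y)}^i\Psi\|_\infty$. Let $E$ be the space of smooth functions of $q$ with finite norm $\sup_j\|\partial_q^j\cdot\|_\infty/M_j$, and let $\Phi(x,y)=\Psi(\cdot,x,y)$. Then $\Phi$ has bounded derivatives, and $\EE[\Psi(q,X_t,Y_t)]=\xi_t(q)$ is a smooth function of $(q,\xi_t)$ whose derivatives are bounded for bounded $\xi_t$. The parameter $q$ may contain the time, the state and other integrals of the same kind. Taking products of such spaces, we cover convolutions and iterated integrals against the law.
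\end{remark}

To state the results we write \eqref{fo:fbsde} as a fixed point problem. For a frozen path $\xi\in\cC$, the first two lines of \eqref{fo:fbsde} form a standard FBSDE. Its value function $u=u^\xi$, for which $Y_t=u(t,X_t)$, solves
\begin{equation}
\label{fo:pde}
\partial_tu+\cL^\xi_tu+F(t,x,u,\partial_xu\,\Sigma,\xi_t)=0,\qquad u(T,\cdot)=G(\cdot,\xi_T).
\end{equation}
Here $\Sigma$ is evaluated at $(t,x,u,\xi_t)$ and
$$
\cL^\xi_t=a:\partial_x^2+b\cdot\partial_x,\qquad a=\tfrac12\Sigma\Sigma^\dagger,\qquad b=B(t,x,u,\partial_xu\,\Sigma,\xi_t).
$$
Let $X^{s,x}$ be the diffusion with generator $\cL^\xi$ started from $x$ at time $s$. We set
$$
\psi_t(x)=\Phi(x,u(t,x)),\qquad
\Theta^\xi(s,t,x)=\EE\bigl[\psi_{t\vee s}(X^{s,x}_{t\vee s})\bigr],
$$
and
\begin{equation}
\label{fo:Gamma}
\Gamma(s,\mu,\xi)=\int_{\RR^d}\Theta^\xi(s,\cdot,x)\,\mu(dx)\in\cC.
\end{equation}
We check below that the solutions of \eqref{fo:fbsde} are in one-to-one correspondence with the elements of
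$$
\cS(s,\mu)=\{\xi\in\cC;\ \xi=\Gamma(s,\mu,\xi)\}.
$$
We call a solution \emph{nondegenerate} if $I-\partial_\xi\Gamma(s,\mu,\xi)$ is invertible. Since $\partial_\xi\Gamma$ is compact, this means that the linearized system has only the zero solution. We call $(s,\mu)$ \emph{regular} if all the elements of $\cS(s,\mu)$ are nondegenerate.

\begin{theorem}
\label{th:main}
Assume (A1--3).

{\rm(i)} For every $(s,\mu)$, the set $\cS(s,\mu)$ is nonempty, compact, and bi-Lipschitz equivalent to a subset of a Euclidean space. The map $\xi\mapsto u^\xi(s,\cdot)$ is one-to-one on $\cS(s,\mu)$.

{\rm(ii)} The regular pairs form an open subset of $[0,T]\times\cP_2(\RR^d)$. On this set the number of solutions is finite, odd and locally constant.

{\rm(iii)} For every $s$, the laws $\mu$ such that $(s,\mu)$ is regular are dense in $\cP_2(\RR^d)$. More precisely, let $(x_j)_{j\ge1}$ be dense in $\RR^d$, let $\varepsilon_j>0$ satisfy $\sum_j\varepsilon_j(1+|x_j|^2)<\infty$, and let the $w_j$ be independent and uniformly distributed on $[0,\varepsilon_j]$. For any $\mu\in\cP_2(\RR^d)$ set
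$$
\mu^w=\frac{\mu+\sum_jw_j\delta_{x_j}}{1+\sum_jw_j}.
$$
Then $(s,\mu^w)$ is almost surely regular.
\end{theorem}

We now turn to the master equation. For a function $U(t,x,\mu)$, let $\delta U/\delta\mu$ be its linear functional derivative. It is defined, up to a constant in $v$, by
$$
U(t,x,\mu')-U(t,x,\mu)=\int_0^1\!\!\int\frac{\delta U}{\delta\mu}\bigl(t,x,(1-\lambda)\mu+\lambda\mu'\bigr)(v)\,(\mu'-\mu)(dv)\,d\lambda.
$$
Put $\xi^U=\int\Phi(v,U(t,v,\mu))\mu(dv)$. Let $\cL^U$ be the operator defined like $\cL^\xi_t$, with $U(t,\cdot,\mu)$ and $\xi^U$ in place of $u(t,\cdot)$ and $\xi_t$. The master equation of \eqref{fo:fbsde} is
\begin{equation}
\label{fo:master}
\begin{split}
\partial_tU+\cL^U[U(t,\cdot,\mu)](x)&+F(t,x,U,\partial_xU\,\Sigma,\xi^U)\\
&+\int\cL^U\Bigl[\frac{\delta U}{\delta\mu}(t,x,\mu)\Bigr](v)\,\mu(dv)=0.
\end{split}
\end{equation}
A solution is \emph{classical} if it is jointly continuous, together with all the derivatives in \eqref{fo:master}.

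\begin{theorem}
\label{th:master}
Assume (A1--3), and let $(s_0,\mu_0)$ be a regular pair with $n$ solutions. There are a neighborhood $\cO$ of $(s_0,\mu_0)$ and classical solutions $U^1,\dots,U^n$ of \eqref{fo:master}, defined for $(t,\mu)\in\cO$ and $x\in\RR^d$, with the following property. For every $(s,\mu)\in\cO$, the functions $U^j(s,\cdot,\mu)$ are distinct, and they are exactly the functions $u^\xi(s,\cdot)$ with $\xi\in\cS(s,\mu)$.
\end{theorem}

The strategy is as follows. The map $\Gamma$ is compact in $\xi$ and linear in $\mu$. By Sard's theorem, it is then enough to show that no nonzero linear functional annihilates both the range of $I-\partial_\xi\Gamma$ and the variations of $\mu$. Such a functional produces a solution of a backward parabolic equation which is constant at the initial time. Although the system is coupled in both directions of time, the source of this equation at time $t$ is controlled by the solution on $[s,t]$ alone. A backward uniqueness argument then shows that the functional is zero.

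\subsection{Preliminaries}

We use two known results.

\vskip4pt
(D) Consider a standard FBSDE whose coefficients are bounded, continuous and Lipschitz in $(x,y,z)$, and whose volatility is uniformly elliptic and independent of $z$. It has a unique solution from every $(t,x)$. Its value function is bounded and Lipschitz in $x$, with constants depending only on these bounds, on $T$ and on the dimensions. See \cite[Theorem 2.6 and Corollary 2.8]{D02}.

\vskip4pt
(S) Let $a,\beta,\gamma\in\cX^k$, with $a$ uniformly elliptic. Then the map
$$
v\mapsto\bigl(\partial_tv+a:\partial_x^2v+\beta\,\partial_xv+\gamma v,\ v_T\bigr),
$$
acting on vector valued functions, is an isomorphism from $\cU^k$ onto $\cX^k\times C_b^{k+5/2}$. The norm of its inverse is controlled by the bounds on the coefficients, and the same bound holds on subintervals. For scalar equations and $k=0$ this is the Schauder theory of \cite{KP}. The principal part being diagonal, the general case follows by interpolation, the method of continuity and differentiation in $x$.

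\vskip4pt
From now on, constants may depend on a bound for $\|\xi\|$.

\begin{lemma}
\label{le:frozen}
For $\xi\in\cC$, equation \eqref{fo:pde} has a unique solution $u^\xi\in\cU^0$. For every $k$, the map $\xi\mapsto u^\xi$ is $C^\infty$ from $\cC$ into $\cU^k$, and it is bounded on bounded sets, as are its derivatives. Its derivative $v$ in a direction $\eta\in\cC$ satisfies
\begin{equation}
\label{fo:v}
v_T=\partial_\xi G(\cdot,\xi_T)\eta_T,\qquad
\|v_t\|_{C^1_b}\le C\Bigl(|\eta_T|+\int_t^T|\eta_r|\,dr\Bigr).
\end{equation}
The solutions of \eqref{fo:fbsde} are in one-to-one correspondence with the elements of $\cS(s,\mu)$.
\end{lemma}

\begin{proof}
Multiply $F$ and $G$ by $\lambda\in[0,1]$. By It\^o's formula, a solution $u\in\cU^0$ of the resulting equation is the value function of the frozen FBSDE. By (D) it is unique, and $u$ and $\partial_xu$ are bounded by a constant. Hence $a$ is bounded in $\cX^0$, and the $\cX^0$ norm of $b\cdot\partial_xu+\lambda F$ is at most $C(1+\|u\|_{\cX^1})$. By (S) and interpolation, $u$ is bounded in $\cU^0$. If $u$ is bounded in $\cU^k$, then $a$ and $b\cdot\partial_xu+\lambda F$ are bounded in $\cX^{k+1}$, so $u$ is bounded in $\cU^{k+1}$.

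By the Arzel\`a-Ascoli theorem, the set of $\lambda$ for which a solution exists is therefore closed. It contains $0$. The equation and its terminal condition define a $C^\infty$ function of $(\lambda,\xi,u)\in\RR\times\cC\times\cU^k$ with values in $\cX^k\times C_b^{k+5/2}$, and its derivative in $u$ is an isomorphism by (S). The implicit function theorem shows that the set of $\lambda$ is open, and it gives the smooth dependence on $\xi$ with the stated bounds.

The derivative $v$ solves a linear system of the form (S), with a source whose $C_b^{5/2}$ norm at time $t$ is at most $C|\eta_t|$. Duhamel's formula gives \eqref{fo:v}.

Finally, let $(X,Y,Z)$ solve the frozen FBSDE from a square integrable initial condition. As in \cite{MPY}, put $Y'_t=u(t,X_t)$ and $Z'_t=\partial_xu(t,X_t)\Sigma(t,X_t,Y_t,\xi_t)$. By It\^o's formula, $(Y-Y',Z-Z')$ solves a backward equation with zero terminal value and a driver bounded by $C(|Y-Y'|+|Z-Z'|)$. It therefore vanishes, and $X$ is the unique strong solution of an equation with generator $\cL^\xi$. The third line of \eqref{fo:fbsde} now reads $\xi=\Gamma(s,\mu,\xi)$, once $\xi$ is extended to $[0,s]$ as a constant.
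\end{proof}

Given $(s,\mu,\xi)$, we write $K=\partial_\xi\Gamma(s,\mu,\xi)$. We denote by $\mu_t$ the law at time $t$ of the diffusion with generator $\cL^\xi$ which has law $\mu$ at time $s$.

\begin{lemma}
\label{le:Gamma}
{\rm(a)} The function $\Theta^\xi(s,t,x)-\Phi(x,0)$ and its derivatives in $x$ are bounded and Lipschitz in $(s,t,x)$. They depend smoothly on $\xi$ in the corresponding norms, with bounds which are uniform on bounded sets. In particular $\Gamma$ is $C^\infty$ in $\xi$, and $\Gamma$ and $K$ are continuous in $(s,\mu,\xi)$.

{\rm(b)} For $t\ge s$, and with $v$ as in \eqref{fo:v},
\begin{equation}
\label{fo:K}
(K\eta)_t=\int\partial_y\Phi(\cdot,u_t)v_t\,d\mu_t+\int_s^t\!\!\int\dot\cL_r\Theta^\xi(r,t,\cdot)\,d\mu_r\,dr,
\end{equation}
where $\dot\cL_r=\dot a_r:\partial_x^2+\dot b_r\cdot\partial_x$ and $|\dot a_r|+|\dot b_r|\le C(|\eta_r|+\|v_r\|_{C_b^1})$.

{\rm(c)} If $\xi$, $\eta$ and the second moment of $\mu$ stay bounded, then $\Gamma(s,\mu,\xi)$ and $K\eta$ stay in a compact subset of $\cC$.
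\end{lemma}

\begin{proof}
For $r\le t$ we have
\begin{equation}
\label{fo:kolmogorov}
\Theta^\xi(r,t,\cdot)=\psi_t+\int_r^t\cL^\xi_{r'}\Theta^\xi(r',t,\cdot)\,dr'.
\end{equation}
Let $e$ be in the unit ball of $E^*$. Then $\langle e,\Theta^\xi(\cdot,t,\cdot)-\Phi(\cdot,0)\rangle$ solves a scalar equation of the form (S) on $[0,t]$. By Lemma \ref{le:frozen}, its coefficients and data are bounded and smooth in $\xi$, in all the norms of (S) and uniformly in $(t,e)$. The same is true of the equation for
$$
\partial_t\Theta^\xi(r,t,x)=\EE\bigl[(\partial_t+\cL^\xi_t)\psi_t(X^{r,x}_t)\bigr].
$$
This proves (a) after pairing with $e$. The bounds hold for derivatives of all orders in $(x,\xi)$ and do not depend on $e$. By Taylor's formula, these derivatives therefore exist in the norm of $E$, and (a) follows.

To get (b), differentiate \eqref{fo:kolmogorov} in the direction $\eta$, apply the Feynman-Kac formula and integrate against $\mu$. The coefficients $\dot a$ and $\dot b$ are the derivatives of $a$ and $b$.

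By (a), the paths in (c) are uniformly bounded and Lipschitz, so it is enough to show that their values stay in a compact subset of $E$. Let $M=\|G\|_\infty+T\|F\|_\infty$, which bounds $u$. For a function $\Psi(x,y)$ with values in $E$, set
$$
[\Psi]=\sup_{x\in\RR^d,\ |y|\le M}\frac{|\Psi|+|\partial\Psi|+|\partial^2\Psi|}{1+|x|^2}.
$$
Keep $u$, $v$ and the diffusion fixed, and replace $\Phi$ by $\Psi$ in \eqref{fo:Gamma} and \eqref{fo:K}. Both expressions are linear in $\Psi$. The first two derivatives of the flow $x\mapsto X_t^{r,x}$ have bounded moments of all orders, so both expressions are bounded by $C[\Psi]$. Now $\Phi$ grows at most linearly and has bounded derivatives. Cutting it off, mollifying it and replacing the convolution by Riemann sums, we can approximate it in the seminorm $[\,\cdot\,]$ by functions with finite dimensional range. Thus the values in question are uniformly as close as we wish to a bounded subset of a finite dimensional space.
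\end{proof}

\subsection{Unique Continuation from the Initial Time}

In this subsection we fix $\xi\in\cS(s,\mu)$. By Lemma \ref{le:Gamma} the path $\xi$ is Lipschitz, so $a$ is Lipschitz in $(t,x)$. For a function $\varphi(t,x)$ we set
$$
\cN_\varphi(t)=\int\bigl(|\varphi_t|+|\partial_x\varphi_t|+|\partial_x^2\varphi_t|\bigr)d\mu_t,
\qquad
\cN^*_\varphi(t)=\cN_\varphi(t)+\int_s^t\cN_\varphi(r)\,dr.
$$
No regularity of $\mu$ is needed. In particular it may be a Dirac mass.

\begin{lemma}
\label{le:uc}
Let $\varphi$ be a vector valued function on $[s,T)\times\RR^d$, smooth in $x$ and Lipschitz in $t$, with $|\partial_x^j\varphi|+|\partial_t\partial_x^j\varphi|\le C_j(1+|x|)$ for every $j$. Assume that $\varphi_s=0$ and that, for almost every $t$ and every $j$,
$$
\partial_t\varphi+a:\partial_x^2\varphi=\beta\,\partial_x\varphi+\gamma\varphi+g,
\qquad
|\partial_x^jg(t,x)|\le C_j(1+|x|)\,\cN^*_\varphi(t),
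$$
where $\beta$ and $\gamma$ belong to every $\cX^k$. Then $\varphi=0$.
\end{lemma}

\begin{proof}
We first choose a weight adapted to $\mu$. With $\langle x\rangle=(1+|x|^2)^{1/2}$, let
$$
\omega(x)=\Bigl(\int e^{-\langle x-x'\rangle}\mu(dx')\Bigr)^{1/2}.
$$
Then $|\partial^j\omega|\le C_j\omega$ and $(1+|x|)\omega\in L^2(\RR^d)$. Since $X$ has bounded coefficients,
$$
\EE\bigl[e^{-\langle x-X_t\rangle}\bigr]\le\EE\bigl[e^{-\langle x-X_s\rangle}e^{|X_t-X_s|}\bigr]\le C\omega(x)^2.
$$
The Sobolev inequality on unit balls gives $|f(x')|^2\le C\sum_{j\le d}\int|\partial^jf(x)|^2e^{-\langle x-x'\rangle}dx$. Writing $\|\cdot\|$ for the norm of $L^2(\RR^d)$, we obtain
$$
\int|f|^2d\mu_t\le C\sum_{j\le d}\|\omega\,\partial^jf\|^2.
$$
Let $\zeta$ be the vector of all the functions $\omega\,\partial_x^j\varphi$ with $j\le d+2$. Then $\cN_\varphi(t)\le C\|\zeta_t\|$. Moreover $\zeta$ is bounded in $H^2$, Lipschitz in time with values in $L^2$, and zero at time $s$. Let $\cA_t=-{\rm div}(a_t\,\partial_x\,\cdot)$. The commutator of $a:\partial_x^2$ with $\partial_x^j$ has order $j+1$, so differentiating the equation gives
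\begin{equation}
\label{fo:ineq}
\|\partial_t\zeta_t-\cA_t\zeta_t\|\le C\Bigl(\|\zeta_t\|_{H^1}+\int_s^t\|\zeta_r\|\,dr\Bigr).
\end{equation}

Shift time so that $s=0$, and let $0<\tau<T$ and $\kappa\ge1$. Let $\chi$ be a smooth nonincreasing function on $[0,\tau]$, equal to $1$ on $[0,\tau/2]$ and to $0$ at $\tau$. Set
$$
\tilde\zeta_t=e^{\kappa(\tau-t)^2/2}\chi(t)\zeta_t,\qquad \cM_t=\cA_t-\kappa(\tau-t),
$$
and
$$
I_\kappa=\int_0^\tau\bigl(\|\cM\tilde\zeta\|^2+\kappa\|\tilde\zeta\|^2\bigr)dt.
$$
The operator $\cM_t$ is symmetric and $\tilde\zeta$ vanishes at $0$ and $\tau$. Hence
$$
-2\int_0^\tau(\partial_t\tilde\zeta,\cM\tilde\zeta)\,dt
=\int_0^\tau\bigl[(\partial_ta\,\partial_x\tilde\zeta,\partial_x\tilde\zeta)+\kappa\|\tilde\zeta\|^2\bigr]dt,
$$
and expanding the square we get
$$
I_\kappa\le\int_0^\tau\|\partial_t\tilde\zeta-\cM\tilde\zeta\|^2dt+C\int_0^\tau\|\partial_x\tilde\zeta\|^2dt.
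$$
Now $\partial_t\tilde\zeta-\cM\tilde\zeta=e^{\kappa(\tau-t)^2/2}[\chi(\partial_t\zeta-\cA\zeta)+\chi'\zeta]$. The factor $e^{\kappa(\tau-t)^2/2}\chi(t)$ is nonincreasing, so its product with the integral in \eqref{fo:ineq} is at most $\int_0^t\|\tilde\zeta_r\|dr$. The function $\chi'$ is supported in $[\tau/2,\tau]$. Therefore
\begin{equation}
\label{fo:carleman}
I_\kappa\le C\int_0^\tau\|\tilde\zeta\|_{H^1}^2dt+C_\tau e^{\kappa\tau^2/4},
\end{equation}
with $C$ independent of $(\tau,\kappa)$ and $C_\tau$ independent of $\kappa$. By ellipticity,
$$
c\|\partial_x\tilde\zeta\|^2\le(\cA\tilde\zeta,\tilde\zeta)\le\|\cM\tilde\zeta\|\,\|\tilde\zeta\|+\kappa\tau\|\tilde\zeta\|^2.
$$
The integral in \eqref{fo:carleman} is thus at most $C(\tau+\kappa^{-1/2})I_\kappa$. If $\tau$ is below a fixed threshold and $\kappa$ is large, it can be absorbed in the left hand side, and
$$
\kappa\,e^{\kappa\tau^2/4}\int_0^{\tau/2}\|\zeta\|^2dt\le I_\kappa\le2C_\tau e^{\kappa\tau^2/4}.
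$$
Letting $\kappa\to\infty$ shows that $\zeta=0$ on $[0,\tau/2]$. Then \eqref{fo:ineq} holds with $\tau/2$ as initial time and the same constant, and we conclude by iteration.
\end{proof}

\begin{proposition}
\label{pr:transversal}
Let $\xi\in\cS(s,\mu)$. Let $\ell\in\cC^*$ be such that $\ell=\ell\circ K$ and the function $x\mapsto\ell(\Theta^\xi(s,\cdot,x))$ is constant. Then $\ell=0$.
\end{proposition}

\begin{proof}
We identify $\ell$ with an $E^*$-valued measure on $[0,T]$ with finite variation measure $|\ell|$. Since $K\eta$ depends only on the restriction of $\eta$ to $[s,T]$, the measure $\ell$ is carried by $[s,T]$. Suppose first that $s<T$. Let $c_0$ be the constant in the statement, and define
$$
\varphi(r,x)=\int_{(r,T]}\bigl\langle\ell(dt),\Theta^\xi(r,t,x)\bigr\rangle-c_0,\qquad s\le r<T.
$$
By \eqref{fo:K} and Fubini's theorem, the identity $\ell=\ell\circ K$ becomes
\begin{equation}
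\label{fo:adjoint}
\ell(\eta)=\int_{[s,T]}\Bigl\langle\ell(dt),\int\partial_y\Phi(\cdot,u_t)v_t\,d\mu_t\Bigr\rangle+\int_s^T\!\!\int\dot\cL_r\varphi_r\,d\mu_r\,dr.
\end{equation}
According to \eqref{fo:v}, the value $\eta_t$ affects $v_r$ only for $r\le t$. Exchanging the order of integration, we get
$$
|\ell(\eta)|\le\int_s^T\rho(t)|\eta_t|\,dt+C_\ell|\eta_T|,\qquad
\rho(t)=C\bigl(\cN^*_\varphi(t)+|\ell|([s,t])\bigr).
$$
The function $\rho$ is bounded. Since $\eta$ is arbitrary, $|\ell|(dt)\le\rho(t)dt$ on $[s,T)$. Inserting this in the definition of $\rho$ and using Gronwall's lemma, we find
\begin{equation}
\label{fo:ell}
|\ell|(dt)\le C\,\cN^*_\varphi(t)\,dt\qquad\text{on }[s,T).
\end{equation}
In particular $\ell$ has no atom at $s$, so that $\varphi_s=0$. By \eqref{fo:kolmogorov},
$$
\varphi_r=\int_{(r,T]}\langle\ell(dt),\psi_t\rangle+\int_r^T\cL^\xi_t\varphi_t\,dt-c_0.
$$
By \eqref{fo:ell}, the first term is Lipschitz in $r$. Its time derivative, and each derivative of the latter in $x$, is bounded by a constant times $(1+|x|)\cN^*_\varphi(r)$. Lemma \ref{le:uc} applies and gives $\varphi=0$. By \eqref{fo:ell} again, $\ell=\ell_T\delta_T$ for some $\ell_T\in E^*$. This is of course also true if $s=T$.

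Identity \eqref{fo:adjoint} now reduces to $\ell_T=\ell_T\circ J$, where
$$
J=\int\partial_y\Phi(\cdot,u_T)\,\partial_\xi G(\cdot,\xi_T)\,d\mu_T.
$$
Assumption (A2) gives $J=J\Pi$ and $\Pi J=0$. Hence $J^2=0$, and $\ell_T=\ell_T\circ J^2=0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

The following consequence of Lemma \ref{le:Gamma} will be used several times.

\vskip4pt
(P) If $(s_k,\mu_k)\to(s,\mu)$, if $(\xi^k)$ is bounded, and if $\xi^k-\Gamma(s_k,\mu_k,\xi^k)\to0$, then a subsequence of $(\xi^k)$ converges to an element of $\cS(s,\mu)$.

\begin{proof}[Proof of {\rm(i)}]
Since the coefficients are bounded, we have $\|\Gamma(s,\mu,\xi)\|\le C(1+\int|x|\,d\mu)$ with $C$ independent of $\xi$. The map $\Gamma(s,\mu,\cdot)$ is compact, so $I-\Gamma(s,\mu,\cdot)$ has Leray-Schauder degree $1$ on large balls. Thus $\cS(s,\mu)$ is nonempty, as in \cite{CD}. It is compact by (P).

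Let $\xi\ne\xi'$ be two solutions and let $\eta=(\xi-\xi')/\|\xi-\xi'\|$. Then
$$
\eta=\int_0^1\partial_\xi\Gamma\bigl(s,\mu,\xi'+\lambda(\xi-\xi')\bigr)\eta\,d\lambda.
$$
By Lemma \ref{le:Gamma}(c), all such $\eta$ lie in one compact subset of the unit sphere. There are therefore $\ell_1,\dots,\ell_k\in\cC^*$ with $\max_i|\ell_i(\eta)|\ge1/2$ for all of them. The map $(\ell_1,\dots,\ell_k)$ is a bi-Lipschitz embedding of $\cS(s,\mu)$ in $\RR^k$.

Suppose next that $\varphi=u^\xi-u^{\xi'}$ vanishes at time $s$. We may assume that $s<T$, as the other case is clear from \eqref{fo:Gamma}. It\^o's formula for $\Theta^{\xi'}(r,t,X_r)$, along the diffusion associated with $\xi$, gives
$$
\xi_t-\xi'_t=\int\bigl[\Phi(\cdot,u^\xi_t)-\Phi(\cdot,u^{\xi'}_t)\bigr]d\mu_t+\int_s^t\!\!\int(\cL^\xi_r-\cL^{\xi'}_r)\Theta^{\xi'}(r,t,\cdot)\,d\mu_r\,dr.
$$
By Gronwall's lemma, $|\xi_t-\xi'_t|\le C\cN^*_\varphi(t)$. Subtracting the two equations \eqref{fo:pde} and using the mean value theorem, we see that $\varphi$ satisfies the assumptions of Lemma \ref{le:uc}. Hence $\varphi=0$ and $\xi=\xi'$.
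\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
Nondegenerate solutions are isolated, so a regular pair has finitely many solutions $\xi^1,\dots,\xi^n$. Each has index $\pm1$, and the indices add up to $1$. Hence $n$ is odd. By the implicit function theorem, each $\xi^j$ extends to a continuous and locally unique branch $\xi^j(s,\mu)$ of nondegenerate solutions near the given pair. By (P), there are no other solutions in a small enough neighborhood.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
The cube $Q=\prod_j[0,\varepsilon_j]$ is compact, and $w\mapsto\mu^w$ is continuous from $Q$ into $\cP_2(\RR^d)$. Let $\Psi(w,\xi)=\xi-\Gamma(s,\mu^w,\xi)$. By (P), the zero set of $\Psi$ is compact. At a zero,
$$
\partial_\xi\Psi=I-K,\qquad
\partial_{w_j}\Psi=\frac{\xi-\Theta^\xi(s,\cdot,x_j)}{1+\sum_iw_i}.
$$
Let $\ell\in\cC^*$ vanish on the range of $I-K$ and on all the vectors $\partial_{w_j}\Psi$. Then $\ell(\Theta^\xi(s,\cdot,x))=\ell(\xi)$ when $x$ is one of the $x_j$, and hence for every $x$. By Proposition \ref{pr:transversal}, $\ell=0$. The range of $I-K$ is closed and has finite codimension. Consequently, for some $k$, the derivative of $\Psi$ with respect to $(w_1,\dots,w_k,\xi)$ is onto. Surjectivity is an open condition and the zero set is compact, so one value of $k$ works at all the zeros.

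Fix $(w_j)_{j>k}$, and let $w'=(w_1,\dots,w_k)$ vary in the open box. Since $I-K$ has index zero, the zeros of $\Psi$ form a separable $C^\infty$ manifold of dimension $k$. The differential of the projection $(w',\xi)\mapsto w'$ on this manifold has kernel $\{0\}\times\ker(I-K)$. By Sard's theorem, for almost every $w'$ this kernel is trivial at all the zeros above $w'$. This means that $(s,\mu^w)$ is regular. The set of regular $w$ is open in $Q$, so Fubini's theorem applies and shows that it has full measure. Density follows by taking the $\varepsilon_j$ small.
\end{proof}

For later use we note that, if $(s,\mu)$ is regular, then
\begin{equation}
\label{fo:errorbound}
{\rm dist}\bigl(\xi,\cS(s,\mu)\bigr)\le C\,\|\xi-\Gamma(s,\mu,\xi)\|
\end{equation}
for $\xi$ in any bounded set. Near the solutions this follows from nondegeneracy, and away from them it follows from (P).

\subsection{Proof of Theorem \ref{th:master}}

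Take for $\cO$ the product of an interval and a ball on which the branches $\xi^j$ are defined, are distinct, and exhaust the solutions. Set $U^j(s,x,\mu)=u^{\xi^j(s,\mu)}(s,x)$. These functions are continuous, and they are distinct by Theorem \ref{th:main}(i). We fix $j$ and drop it from the notation.

Since $\Gamma$ is linear in $\mu$, the implicit function theorem along segments gives
$$
\frac{\delta U}{\delta\mu}(s,x,\mu)(v)=\Bigl[\partial_\xi u^\xi\,(I-K)^{-1}\Theta^\xi(s,\cdot,v)\Bigr](s,x),\qquad\xi=\xi(s,\mu).
$$
We shrink $\cO$ so that $(I-K)^{-1}$ is bounded. By Lemmas \ref{le:frozen} and \ref{le:Gamma}, the first two derivatives of this expression in $v$ are bounded and jointly continuous. So are $\partial_xU$ and $\partial_x^2U$.

Let $s<T$ and $\xi=\xi(s,\mu)$. For $h>0$, the path $(\xi_{t\vee(s+h)})_t$ belongs to $\cS(s+h,\mu_{s+h})$, and it tends to $\xi$ as $h\to0$. For small $h$ it therefore lies on the same branch, so that $U(s+h,x,\mu_{s+h})=u^\xi(s+h,x)$. Writing $\mu^\lambda=(1-\lambda)\mu+\lambda\mu_{s+h}$, we get
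\begin{multline*}
U(s+h,x,\mu)-U(s,x,\mu)=u^\xi(s+h,x)-u^\xi(s,x)\\
-\int_0^1\!\!\int_s^{s+h}\!\!\int\cL^\xi_r\Bigl[\frac{\delta U}{\delta\mu}(s+h,x,\mu^\lambda)\Bigr](v)\,\mu_r(dv)\,dr\,d\lambda.
\end{multline*}
We divide by $h$, let $h\to0$, and use \eqref{fo:pde} and the identity $\xi_s=\xi^U$. This gives \eqref{fo:master} for the right derivative in time. All the other terms are continuous, so $U$ is $C^1$ in time. \qed

\subsection{An Example of Exceptional Initial Condition}

Part (i) of Theorem \ref{th:main} is the only restriction on the topology of the solution set at a given initial condition. Let $\Lambda\subset\RR^d$ be any nonempty compact set and let $y_0\in\Lambda$. Choose a smooth function $\theta$ which vanishes exactly on $\Lambda$ and equals $1$ outside a ball. Then $G(y)=y-\theta(y)(y-y_0)$ is bounded. Choose $B$ smooth, compactly supported and equal to the identity on the range of $G$. On $[0,1]$, consider the following variant of the example of \cite{CD}:
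$$
dX_t=B(Y_t)\,dt+dW_t,\quad X_0=0,\qquad dY_t=Z_t\,dW_t,\quad Y_1=G(\EE[X_1]).
$$
In any solution $Y$ is a constant $y$, and the system reduces to $y=G(y)$. The solutions are thus parametrized by $\Lambda$.

\section{\textbf{Applications}}
\label{se:applications}

\subsection{Large Games with Noisy Observation}

Let $A\subset\RR^d$ be compact and convex. Let $L:\RR^d\times A\to\RR$ be bounded, continuous and uniformly Lipschitz in $x$, with $L(x,\alpha)-c|\alpha|^2$ convex in $\alpha$ for some $c>0$. We are also given costs $f(t,x,\xi)$ and $g(x,\xi)$, an observation function $h(t,x,\xi)$ with values in $\RR^q$, and a function $\Phi:\RR^d\to E$. These four functions are bounded and smooth, with bounded derivatives of all orders. Set
$$
\hat\alpha(x,z)=\mathop{\rm argmin}_{\alpha\in A}\bigl[\alpha\cdot z+L(x,\alpha)\bigr],
\qquad
R=\|\partial_xg\|_\infty+T\bigl(\|\partial_xf\|_\infty+{\rm Lip}_xL\bigr).
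$$
We assume that $\hat\alpha$ and $L(x,\hat\alpha)$ are smooth, with bounded derivatives, on $\RR^d\times\{|z|\le R+1\}$. An example is $L=|\alpha|^2/2$ with $A$ a large ball.

In the game with $N$ players, player $i$ has a state $X^i$ and receives a signal $O^i$:
\begin{equation}
\label{fo:Ngame}
dX^i_t=\alpha^i_t\,dt+dW^i_t,\qquad
dO^i_t=h(t,X^i_t,\xi^N_t)\,dt+d\widetilde W^i_t,\qquad
\xi^N_t=\frac1N\sum_{j=1}^N\Phi(X^j_t).
\end{equation}
The initial states have law $\mu$ and the signals start from $0$. The initial states and the Wiener processes are all independent. A \emph{strategy} of player $i$ is an $A$-valued progressively measurable functional of $(X^i,O^i)$. Strategies which agree almost everywhere are identified. By Girsanov's theorem, a profile $\alpha=(\alpha^1,\dots,\alpha^N)$ determines a unique law $\PP^\alpha$ for \eqref{fo:Ngame}. Player $i$ minimizes
$$
J^i(\alpha)=\EE^\alpha\Bigl[\int_0^T\bigl(L(X^i_t,\alpha^i_t)+f(t,X^i_t,\xi^N_t)\bigr)dt+g(X^i_T,\xi^N_T)\Bigr].
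$$
The strategies are in closed loop, in the sense that a deviation changes the signals, and hence the actions, of the other players. Since $h$ can be multiplied by any constant, the observation noise can be arbitrarily small, provided it does not depend on $N$.

In the mean field game, a representative player faces a deterministic path $\xi$ in place of $\xi^N$. Using the same control from two initial states shows that her value function is $R$-Lipschitz. Let $\pi$ be a smooth, compactly supported map from $\RR^d$ into the ball of radius $R+1$, equal to the identity on the ball of radius $R+1/2$. Consider \eqref{fo:fbsde} with $s=0$, $p=1$ and
\begin{equation}
\label{fo:mfg}
\Sigma=I_d,\qquad B=\hat\alpha(x,\pi(z)),\qquad F=L(x,B)+f,\qquad G=g.
\end{equation}
Assumptions (A1--3) hold with $\Pi=I$. As long as $|\partial_xu^\xi|\le R+1/2$ on $[t,T]$, the verification theorem identifies $u^\xi$ with the value function on this interval, so that in fact $|\partial_xu^\xi|\le R$ there. By continuity this bound holds on $[0,T]$, and the truncation $\pi$ plays no role. Hence $\cS=\cS(0,\mu)$ is the set of equilibria of the mean field game.

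We write $\Gamma(\xi)=\Gamma(0,\mu,\xi)$. We denote by $\hat\alpha^\xi(t,x)=\hat\alpha(x,\partial_xu^\xi(t,x))$ the optimal feedback and by $X^\xi$ the optimal state. To compare a profile with an equilibrium we use
$$
d_N(\alpha,\xi)=\sup_{|\phi|\le1}\EE^\alpha\Bigl|\frac1N\sum_{i=1}^N\phi(X^i)-\EE[\phi(X^\xi)]\Bigr|,
$$
where $\phi$ ranges over the Borel functions on path space.

\begin{theorem}
\label{th:games}
For every $\mu\in\cP_2(\RR^d)$ and every $N$, there is a symmetric Nash equilibrium. The quantity $\inf_{\xi\in\cS}d_N(\alpha,\xi)$ tends to $0$ as $N\to\infty$, uniformly over all the Nash equilibria $\alpha$.

Suppose moreover that $\mu$ is in the open dense set of laws for which $(0,\mu)$ is regular for \eqref{fo:mfg}, and write $\cS=\{\xi^1,\dots,\xi^n\}$. Then there is a constant $C$ such that the following holds for all large $N$.

{\rm(a)} Every Nash equilibrium $\alpha$ satisfies $d_N(\alpha,\xi^j)\le CN^{-1/4}$ for some $j$.

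{\rm(b)} For every $j$, there is a symmetric Nash equilibrium $\alpha$ with $d_N(\alpha,\xi^j)\le CN^{-1/4}$.

{\rm(c)} If $h=0$, there are exactly $n$ Nash equilibria. In the $j$-th one, all the players use the same feedback function of their own state, and its uniform distance to $\hat\alpha^{\xi^j}$ is at most $C/N$.
\end{theorem}

We shall use the following elementary estimate, which is valid in any Banach space. Let $k$ be a function on $E$ with bounded first and second derivatives, and let $V_1,\dots,V_N$ be independent, uniformly bounded random elements of $E$. Then
\begin{equation}
\label{fo:lindeberg}
\Bigl|\EE\Bigl[k\Bigl(\frac1N\sum_jV_j\Bigr)\Bigr]-k\Bigl(\frac1N\sum_j\EE[V_j]\Bigr)\Bigr|\le\frac CN.
\end{equation}
To see this, replace the $V_j$ by their means one at a time. The first order term is centered, so each step costs $C/N^2$. The same bound holds if the first expectation is conditioned on one of the $V_j$.

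\subsection{Convergence of Nash Equilibria}

For a strategy $\beta$ and a path $\xi\in\cC$, let $\QQ^{\beta,\xi}$ be the law of a single pair $(X,O)$ with drifts $\beta$ and $h(t,X_t,\xi_t)$. Given a profile $\alpha$, consider the equation
\begin{equation}
\label{fo:xialpha}
\xi_t=\frac1N\sum_{i=1}^N\EE^{\QQ^{\alpha^i,\xi}}[\Phi(X_t)],\qquad0\le t\le T.
\end{equation}
By Pinsker's inequality, replacing $\xi$ by $\xi'$ moves the right hand side by at most $C(\int_0^t|\xi_r-\xi'_r|^2dr)^{1/2}$. The right hand side is thus a contraction for a weighted supremum norm, and \eqref{fo:xialpha} has a unique solution $\xi^\alpha$. Changing one strategy moves $\xi^\alpha$ by at most $C/N$. We write $H$ for the relative entropy and $d_{\rm TV}$ for the total variation distance.

\begin{lemma}
\label{le:chaos}
Let $\QQ=\bigotimes_i\QQ^{\alpha^i,\xi^\alpha}$. Then $H(\PP^\alpha|\QQ)\le C$, uniformly in $N$ and $\alpha$. If $\alpha^i$ is a best response to the other strategies, and if $\|\xi-\xi^\alpha\|\le C_0/N$, then
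\begin{equation}
\label{fo:tv}
d_{\rm TV}\bigl(\QQ^{\alpha^i,\xi},\QQ^{\hat\alpha^\xi,\xi}\bigr)\le CN^{-1/4},
\end{equation}
where $C$ depends only on $C_0$ and the data.
\end{lemma}

\begin{proof}
Let $k$ be $f(t,\cdot)$, $g$ or a component of $h(t,\cdot)$. Put $\Delta^i_t=k(X^i_t,\xi^N_t)-k(X^i_t,\xi^\alpha_t)$. Under $\QQ$ the players are independent. Conditionally on $X^i$, the mean of $\Delta^i_t$ is $O(1/N)$ by \eqref{fo:lindeberg}, and changing one of the other states moves $\Delta^i_t$ by $O(1/N)$. The bounded differences inequality gives $\EE^\QQ[\exp(cN|\Delta^i_t|^2)]\le2$ for some $c>0$. Let $H_t$ be the relative entropy of $\PP^\alpha$ with respect to $\QQ$ up to time $t$. The entropy inequality yields
$$
cN\,\EE^\alpha\bigl[|\Delta^i_t|^2\bigr]\le H_t+\log2.
$$
The two measures differ only through the drifts of the signals, so
$$
H_t=\frac12\sum_i\int_0^t\EE^\alpha\bigl[|h(r,X^i_r,\xi^N_r)-h(r,X^i_r,\xi^\alpha_r)|^2\bigr]dr\le C\int_0^t(1+H_r)\,dr.
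$$
Hence $H_T\le C$. It follows that, for every profile and every $\xi$ within $O(1/N)$ of $\xi^\alpha$,
\begin{equation}
\label{fo:lln}
\EE^\alpha\bigl[|k(X^i_t,\xi^N_t)-k(X^i_t,\xi_t)|^2\bigr]\le C/N.
\end{equation}

We use \eqref{fo:lln} for $f$ and $g$, and apply It\^o's formula to $u^\xi(t,X^i_t)$. This gives
$$
J^i(\alpha)=\int u^\xi(0,\cdot)\,d\mu+\EE^\alpha\int_0^T\gamma_t\,dt+O(N^{-1/2}),
$$
where $\gamma_t$ is the excess of $\alpha^i_t\cdot\partial_xu^\xi(t,X^i_t)+L(X^i_t,\alpha^i_t)$ over its minimum on $A$. By convexity, $\gamma_t\ge c|\alpha^i_t-\hat\alpha^\xi(t,X^i_t)|^2$. If player $i$ deviates to $\hat\alpha^\xi$, the same formula holds with the same $\xi$ and with $\gamma=0$. A best response therefore satisfies
\begin{equation}
\label{fo:nearoptimal}
\EE^\alpha\int_0^T|\alpha^i_t-\hat\alpha^\xi(t,X^i_t)|^2dt\le CN^{-1/2}.
\end{equation}
Let $\PP'$ be obtained from $\PP^\alpha$ by changing the drift of $O^i$ to $h(t,X^i_t,\xi_t)$. Let $\PP''$ be obtained by also changing the drift of $X^i$ to $\hat\alpha^\xi$. Their $i$-th marginals are the two measures in \eqref{fo:tv}. By \eqref{fo:lln} and \eqref{fo:nearoptimal}, both $H(\PP^\alpha|\PP')$ and $H(\PP^\alpha|\PP'')$ are at most $CN^{-1/2}$. Pinsker's inequality gives \eqref{fo:tv}.
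\end{proof}

Let now $\alpha$ be a Nash equilibrium. Since $\Gamma(\xi)_t$ is the expectation of $\Phi(X_t)$ under $\QQ^{\hat\alpha^\xi,\xi}$, we deduce from \eqref{fo:xialpha} and \eqref{fo:tv} that
\begin{equation}
\label{fo:almostfixed}
\|\xi^\alpha-\Gamma(\xi^\alpha)\|\le CN^{-1/4}.
\end{equation}
Hoeffding's inequality under $\QQ$ and the bound on $H(\PP^\alpha|\QQ)$ show that $N^{-1}\sum_i\phi(X^i)$ is within $CN^{-1/2}$ of its $\QQ$-mean in $L^1(\PP^\alpha)$. Moreover, the law of $X^\xi$ is Lipschitz in $\xi$ for $d_{\rm TV}$, by Lemma \ref{le:frozen} and Pinsker's inequality. Together with \eqref{fo:tv}, this gives
\begin{equation}
\label{fo:dN}
d_N(\alpha,\xi)\le C\bigl(N^{-1/4}+\|\xi^\alpha-\xi\|\bigr),\qquad\xi\in\cS.
\end{equation}
The convergence statement for arbitrary $\mu$ follows from \eqref{fo:almostfixed}, \eqref{fo:dN} and (P). Statement (a) follows from \eqref{fo:almostfixed}, \eqref{fo:dN} and \eqref{fo:errorbound}.

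\subsection{Construction of Exact Nash Equilibria}

We now prove existence and statement (b). Let $\PP_0$ be the law of one pair $(X,O)$ without drift, and let $\cE$ denote the stochastic exponential. We represent a strategy $\beta$ by its density $D=\cE(\int\beta\cdot dX)_T$, and we write $D_t$ for the associated martingale. The set $\cD$ of these densities is bounded in every $L^r(\PP_0)$ with $r<\infty$. It consists of the nonnegative variables $D=1+\int_0^T\nu_t\cdot dX_t$ in $L^2(\PP_0)$ such that $\nu_t\in D_tA$. Hence $\cD$ is convex and closed in $L^2(\PP_0)$. We give it the weak topology, for which it is compact and metrizable.

\vskip4pt
\emph{The best response map.} Suppose that player $1$ uses $\beta'$, with density $D'$, and that all the others use the density $D$. The density of $\PP^\alpha$ with respect to $\PP_0^{\otimes N}$ is the product of $D'\otimes D^{\otimes(N-1)}$ and of a Girsanov factor for the signals. This factor does not depend on the strategies and has moments of all orders. Integrating out the players $2,\dots,N$, we write the cost of player $1$ as
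$$
J(D',D)=\EE_0\Bigl[\int_0^T\rho^D_t\,D'_t\,L(X_t,\beta'_t)\,dt+\sigma^DD'\Bigr].
$$
Here $\rho^D>0$ and $\sigma^D$ are the integrals of fixed square integrable kernels against $D^{\otimes(N-1)}$. Weak convergence of $D$ implies weak convergence of $D^{\otimes(N-1)}$, and Hilbert-Schmidt operators are compact. Therefore $D\mapsto(\rho^D,\sigma^D)$ is continuous from $\cD$ into $L^2(dt\otimes\PP_0)\times L^2(\PP_0)$ with its norm topology. It follows that $J$ is continuous in $D$, uniformly in $D'$.

As a function of $D'$, the cost is continuous for the $L^2$ norm, because convergence of $D'$ in this norm implies convergence of $\beta'$ in measure. The strategy associated with $\lambda D'+(1-\lambda)D''$ is the average of $\beta'_t$ and $\beta''_t$ with weights proportional to $\lambda D'_t$ and $(1-\lambda)D''_t$. Hence $J(\cdot,D)$ is strictly convex, and so it is also weakly lower semicontinuous. It has a unique minimizer $\mathsf B_N(D)$, and $\mathsf B_N:\cD\to\cD$ is continuous. Its fixed points are the symmetric Nash equilibria, and one exists by the Schauder-Tychonoff theorem.

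\vskip4pt
\emph{The limit of the best response map.} Let $\Xi(D)$ be the solution of \eqref{fo:xialpha} for the symmetric profile with density $D$. It does not depend on $N$, and it is characterized by
$$
\xi=\EE_0\bigl[D\,\cE^\xi\,\Phi(X_\cdot)\bigr],\qquad
\cE^\xi=\cE\Bigl(\int h(t,X_t,\xi_t)\cdot dO_t\Bigr)_T.
$$
For fixed $\xi$, the kernel $\cE^\xi\Phi(X_\cdot)$ belongs to $L^2(\PP_0;\cC)$, so the right hand side is a compact linear function of $D$. It is also a contraction in $\xi$, uniformly in $D$. Hence $\Xi:\cD\to\cC$ is continuous.

Let $\mathsf D(\xi)$ be the density of the feedback $\hat\alpha^\xi$. The map $\mathsf D:\cC\to\cD$ is continuous. Since this feedback ignores the signal,
$$
\Xi\circ\mathsf D=\Gamma.
$$
Set $\mathsf B=\mathsf D\circ\Xi$. For $\xi=\Xi(D)$, estimate \eqref{fo:tv} reads $\EE_0[|\mathsf B_N(D)-\mathsf B(D)|\,\cE^\xi]\le CN^{-1/4}$. The moments of $1/\cE^\xi$ and of the elements of $\cD$ are uniformly bounded. By H\"older's inequality, $\mathsf B_N\to\mathsf B$ in $L^2(\PP_0)$, uniformly on $\cD$.

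\vskip4pt
\emph{The index.} The compact convex metrizable set $\cD$ is an absolute retract. We can therefore use the fixed point index for compact maps of absolute neighborhood retracts \cite[\S12]{GD}. This index extends the Leray-Schauder index. It is invariant under homotopies without fixed points on the boundary, and it vanishes if there is no fixed point. It is also commutative: the two compositions of two maps have the same index on corresponding open sets.

Let $V\subset\cC$ be a small open ball centered at $\xi^j$ whose closure contains no other solution, and let $V'=\Xi^{-1}(V)$. The image under $\Xi$ of a fixed point of $\mathsf B$ is a fixed point of $\Gamma$, so $\mathsf B$ has no fixed point on $\partial V'$. By commutativity and nondegeneracy,
$$
{\rm ind}(\mathsf B,V')={\rm ind}(\Gamma,V)=\pm1.
$$
The set $\partial V'$ is compact. For large $N$, none of the maps $(1-\lambda)\mathsf B+\lambda\mathsf B_N$ with $\lambda\in[0,1]$ has a fixed point on it, since otherwise a limit point would be fixed by $\mathsf B$. Hence ${\rm ind}(\mathsf B_N,V')\ne0$, and there is a symmetric Nash equilibrium $\alpha$ with $\xi^\alpha\in V$. By \eqref{fo:almostfixed} and \eqref{fo:errorbound}, we have $\|\xi^\alpha-\xi^j\|\le CN^{-1/4}$. Statement (b) follows from \eqref{fo:dN}.

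\subsection{Counting the Nash Equilibria}

It remains to prove (c), so we assume that $h=0$. Let $\cG$ be the Banach space of pairs $\mathsf c=(\tilde f,\tilde g)$, with $\tilde f\in\cX^1$ continuous and $\tilde g\in C_b^{7/2}$. Let $u^{\mathsf c}$ solve \eqref{fo:pde} for the coefficients \eqref{fo:mfg}, with $(f,g)$ replaced by $\mathsf c$. The proof of Lemma \ref{le:frozen} shows that $\mathsf c\mapsto u^{\mathsf c}$ is smooth from $\cG$ into $\cU^1$.

Let $X^{\mathsf c}$ be the state with initial law $\mu$ and drift $B(x,\partial_xu^{\mathsf c})$. The noise is additive, so $X^{\mathsf c}-W$ solves an ordinary differential equation. Hence $\mathsf c\mapsto X^{\mathsf c}$ is pathwise $C^1$, and on bounded sets its derivative is bounded and Lipschitz, with deterministic constants. We define two $C^1$ maps by
$$
\mathsf M(\mathsf c)=\bigl(\EE[\Phi(X^{\mathsf c}_t)]\bigr)_t\in\cC,\qquad
\mathsf C(\xi)=\bigl((t,x)\mapsto f(t,x,\xi_t),\ g(\cdot,\xi_T)\bigr)\in\cG.
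$$
Then $\Gamma=\mathsf M\circ\mathsf C$. The fixed points of $\mathsf C\circ\mathsf M$ are therefore the $n$ distinct points $\bar{\mathsf c}^j=\mathsf C(\xi^j)$. They are nondegenerate, because an operator $I-PP'$ is invertible whenever $I-P'P$ is.

Since $h=0$, the players are independent under every profile. Player $i$ thus solves a standard control problem with costs $\mathsf c^i=(\tilde f^i,\tilde g^i)$, where
$$
\tilde f^i(t,x)=\EE\Bigl[f\Bigl(t,x,\frac1N\Phi(x)+\frac1N\sum_{k\ne i}\Phi(X^k_t)\Bigr)\Bigr]
$$
and $\tilde g^i$ is defined in the same way. These costs are bounded in $\cG$. Their Lipschitz constants in $x$ exceed those of $f$ and $g$ by at most $C/N$, so the truncation is again inactive for large $N$. By the verification theorem, the only best response is the feedback associated with $u^{\mathsf c^i}$.

In a Nash equilibrium, $X^i$ therefore has the law of $X^{\mathsf c^i}$. The definitions of $\mathsf c^i$ and $\mathsf c^k$ differ by a single term in the sum. Driving $X^{\mathsf c^i}$ and $X^{\mathsf c^k}$ by the same noise and initial state, we get $\|\mathsf c^i-\mathsf c^k\|\le(C/N)\|\mathsf c^i-\mathsf c^k\|$. For large $N$, all the equilibria are thus symmetric. They are in one-to-one correspondence with the fixed points of the map $\mathsf C_N$ which sends $\mathsf c$ to the costs of player $1$ when $X^2,\dots,X^N$ are independent copies of $X^{\mathsf c}$.

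Estimate \eqref{fo:lindeberg}, applied to $f$, $g$ and their derivatives in $x$, gives $\mathsf C_N=\mathsf C\circ\mathsf M+O(1/N)$. The derivative of the running cost in $\mathsf C_N$, in a direction $\dot{\mathsf c}$, is
$$
\frac{N-1}N\,\EE\Bigl[\partial_\xi f\Bigl(t,x,\frac1N\Phi(x)+\frac1N\sum_{k\ge2}\Phi(X^k_t)\Bigr)\,\partial_x\Phi(X^2_t)\,\dot X^2_t\Bigr],
$$
where $|\dot X^2_t|\le C\|\dot{\mathsf c}\|$. The terminal cost is similar. Applying \eqref{fo:lindeberg} conditionally on the noise and initial state of player $2$, we see that $\mathsf C_N-\mathsf C\circ\mathsf M$ is $O(1/N)$ in the $C^1$ norm on bounded sets.

By the inverse function theorem, for large $N$ the map $\mathsf C_N$ has exactly one fixed point in a fixed small ball around each $\bar{\mathsf c}^j$, and this point is within $C/N$ of $\bar{\mathsf c}^j$. There is no other fixed point. Indeed, if $\mathsf c=\mathsf C_N(\mathsf c)$, then $\xi=\mathsf M(\mathsf c)$ satisfies $\mathsf c=\mathsf C(\xi)+O(1/N)$ and $\xi=\Gamma(\xi)+O(1/N)$. By \eqref{fo:errorbound}, $\mathsf c$ is within $C/N$ of some $\bar{\mathsf c}^j$. The feedback is a Lipschitz function of $\mathsf c$ on bounded sets, so (c) follows. This completes the proof of Theorem \ref{th:games}. \qed

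\subsection{Control of McKean-Vlasov Dynamics}

The second application in \cite{CD} is the Pontryagin system of a McKean-Vlasov control problem. Its driver contains integrals, against the law of $(X_t,Y_t)$, of functions which themselves depend on the law of $X_t$. Its terminal condition involves only $X_T$ and its law. By Remark \ref{re:features}, this system has the form \eqref{fo:fbsde} when the data depend on the law through smooth integral functionals. Whenever its coefficients satisfy (A1--3), Theorem \ref{th:main} shows that, for an open and dense set of initial laws, the problem has a finite, odd number of extremals. All of them are nondegenerate, whether or not they are optimal.

\end{document}
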